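\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref,titlesec}
\renewcommand{\thesection}{\Roman{section}}
\titleformat{\section}{\Large\scshape\filcenter}{Part\ \thesection\,---}{0.3ex}{}
\titleformat{\subsection}{\large\scshape\filcenter}{\thesubsection.}{0.5ex}{}
\titleformat{\subsubsection}[runin]{\bfseries}{\thesubsubsection.}{0.5ex}{}[.]

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theorem1}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{remarks*}{Remarks}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathrm{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
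\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\bark}{{\overline{k}}}
\newcommand{\ul}{\underline}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\ZZ}{\mathscr{Z}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\Cs}{\mathsf{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\MM}{\mathcal{M}}

\title{The classification of non-minimal pseudo-reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20G15; Secondary 14L15, 11E81}

\begin{document}

\begin{abstract}
The Conrad--Prasad classification covers the pseudo-reductive groups that are locally of minimal type. This condition can fail in characteristic $2$, and the remaining groups have not been classified even in rank one. We classify them, in every rank and up to the usual ambiguity of a commutative group. Over a separably closed field, each pseudo-semisimple group is a central quotient of one explicit extension of a group on the Conrad--Prasad list. The kernel of that extension has one factor for each simple root, and each factor is obtained from a group of symmetric matrices defined by equations of degree at most two.

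In the second half of the paper we compute these kernels by linear algebra. We realise all pseudo-simple groups of type $A_1$ as quotients of groups of $2\times2$ matrices over commutative Clifford algebras. We also determine exactly which group schemes obstruct a simply connected group from being of minimal type, when the field has infinite degree of imperfection.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a field. A smooth connected affine $k$-group $G$ is \emph{pseudo-reductive} if it has no non-trivial smooth connected unipotent normal $k$-subgroup, and \emph{pseudo-semisimple} if it is also perfect. The structure theory of \cite{CGP15,CP16} builds $G$ from a commutative group and an explicit list of pseudo-simple groups, provided that $G$ is \emph{locally of minimal type}. This hypothesis is automatic unless $k$ has characteristic $2$ and $[k:k^2]>2$, but it is not always satisfied. In their work on simple modules, Bate and Stewart single out the non-minimal groups of rank one in characteristic $2$ as the remaining obstacle to a full classification \cite[\S A.2]{BS24}. They can avoid these groups, since unipotent normal subgroups act trivially on simple modules. Our purpose is to classify them, together with their counterparts of higher rank.

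A pseudo-reductive group $G$ has a largest central unipotent subgroup scheme $\CC_G$, and is of \emph{minimal type} when $\CC_G=1$. It is \emph{simply connected} if the maximal reductive quotient of $G_\bark$ is semisimple and simply connected. We call $H$ a \emph{CP-group} if it is pseudo-semisimple, simply connected and of minimal type. These groups are known from \cite{CGP15,CP16}.

Suppose now that $k$ is separably closed of characteristic $2$. For a $k$-group scheme $Z$, let $Z^\natural$ be its largest smooth connected subgroup, and call $Z$ \emph{thin} if $Z^\natural=1$. Each simple root $a$ of a CP-group carries a piece of linear algebra $D_a$ describing its root group (Proposition~\ref{prop:CP}). Unless $2a$ is a root, $D_a$ consists of a finite purely inseparable extension $K/k$ and a subspace $V\subseteq K$ over $F:=kK^2$ which contains $1$ and generates $K$. Choose an $F$-basis $e_1,\dots,e_N$ of $V$. Let $\ZZ(V)$ be the additive group scheme whose $R$-points are the symmetric matrices $(c_{ij})$ over $F\otimes_kR$ with
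\[
c_{ii}=\sum_j e_j^2c_{ij}^2\quad(1\le i\le N),\qquad \sum_i e_i^2c_{ii}=0,\qquad \sum_{i,j}c_{ij}\,e_i\,de_j=0,
\]
the last equation being taken in $\Omega^1_{K/k}\otimes_kR$. Put $\pi(D_a)=\pi(V):=\ZZ(V)/\ZZ(V)^\natural$. If $2a$ is a root there are similar equations, given in \S\ref{sec:W}.

Here is the classification.

\begin{theorem1}\label{thm:one}
Let $k$ be separably closed of characteristic $2$.
\begin{enumerate}
\item Each CP-group $H$, with set of simple roots $\Delta$, has a canonical pseudo-semisimple central extension
\[1\longrightarrow \prod_{a\in\Delta}\pi(D_a)\longrightarrow \hH\longrightarrow H\longrightarrow 1 .\]
\item The pseudo-semisimple $k$-groups are exactly the quotients $\hH/Z$, where $H$ is a CP-group and $Z$ is a subgroup scheme of the centre $Z_{\hH}$ such that $Z_{\hH}/Z$ is thin.
\item The group $\hH/Z$ determines $H$ up to isomorphism and $Z$ up to the action of $\Aut(H)$. In types $A_1$, $B_n$, $C_n$ and $BC_n$ this action is trivial.
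\end{enumerate}
\end{theorem1}

\begin{remarks*}\leavevmode
\begin{enumerate}
\item If $V=K$ then $\pi(V)=1$. So only the types listed in (iii) contribute anything new. The Cartan subgroups of $\hH$ are given by equations too (\S\ref{sec:W}), and $Z_{\hH}$ is the preimage of $Z_H$.

\item Over any field of characteristic $2$, it follows that every pseudo-reductive group arises from the generalised standard construction once $H$ is replaced by $\hH$; see Corollary~\ref{cor:anyfield}. A commutative pseudo-reductive group is part of the input, as it is in every characteristic. We do not classify those.

\item The closest earlier work is in \cite[\S4.2, App.~B]{CP16}. It gives examples, going back to Gabber and using Clifford algebras, of groups that are not locally of minimal type. The universal extension of \cite[Thm.~5.1.3]{CP16} is complementary to ours: its kernel has no non-trivial unipotent subgroup, whereas ours is unipotent.

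\item The equations are suggested by the theory of symmetric bilinear forms over a field $K$ of characteristic $2$, where the form $\langle v\rangle$ is studied through the tensor $v\otimes v^{-1}\in K\otimes_{K^2}K$; see \cite{Kat82}. No result of that theory is needed. The reduction of central extensions to a Cartan subgroup follows the pattern of \cite{Ste68}, and birational group laws were used to construct pseudo-reductive groups in \cite[Ch.~9]{CGP15}.
\end{enumerate}
\end{remarks*}

The paper is in two parts. Part~\ref{parti} proves Theorem~\ref{thm:one}. The key point is that our equations define a group in which a generic element is \emph{uniquely} a sum of rank one matrices of a prescribed shape (Proposition~\ref{prop:chol}). This allows every relation in the group to be lifted through an arbitrary thin kernel.

Part~\ref{partii} makes the answer concrete. Two chains of vector subspaces compute $\pi(D)$. They also compute the dimension of the Cartan subgroups $V^*_{K/k}$ of the rank one groups, a difficulty raised in \cite[\S II.4]{BS24}. We then return to rank one. Given $V$ as above, with $e_N=1$, form the commutative Clifford algebra
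\[Q:=F[X_1,\dots,X_{N-1}]/(X_i^2-e_i^2),\]
and embed $V$ in $Q$ by $e_i\mapsto X_i$ and $1\mapsto1$. Let $\VV\subseteq\R_{Q/k}(\SL_2)$ be the subgroup generated by the upper and lower elementary matrices with off-diagonal entry in $V$. This is a form of Vahlen's matrix group; compare \cite{McI16}.

\begin{theorem1}\label{thm:two}
Let $k$ be separably closed of characteristic $2$.
\begin{enumerate}
\item The pseudo-simple $k$-groups of type $A_1$ are exactly the quotients $\VV/Z$, where $Z$ is a subgroup scheme of the group $S$ of scalar matrices in $\VV$ and $S/Z$ is thin. The quotient determines $K$, and determines $V$ up to a factor in $K^\times$. For fixed $V$ it determines $Z$.
\item Suppose $[k:k^2]=\infty$. A $k$-group scheme is isomorphic to $\CC_G$ for some simply connected pseudo-semisimple $G$ if and only if it is a thin subgroup of a vector group. One can always take $G$ of type $A_1$.
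\end{enumerate}
\end{theorem1}

\section{Proof of Theorem~\ref{thm:one}}\label{parti}

\subsection{Preliminaries}

\begin{center}\framebox{Outside \S\ref{sec:anyfield}, the field $k$ is separably closed of characteristic $2$.}\end{center}

Groups are affine $k$-group schemes of finite type, and subgroups and kernels are scheme-theoretic. A finite-dimensional $k$-space $Y$ gives a vector group $\ul Y:R\mapsto Y\otimes_kR$. For a finite $k$-algebra $A$ we write $\ul A^\times=\R_{A/k}(\Gm)$. A \emph{central quotient} is a surjective homomorphism between smooth connected groups whose kernel is central.

\subsubsection{Thin groups}
The closure of $Z(k)$ in a group $Z$ is its largest smooth subgroup, and $Z^\natural$ is the identity component of this closure. Thus $Z$ is thin if and only if $Z(k)$ is finite. Since $k$-points are schematically dense in any smooth $k$-scheme, \emph{every rational map from a smooth connected $k$-scheme to a thin group is constant}. If $Z$ is commutative then $Z/Z^\natural$ is thin, because an extension of smooth connected groups is smooth and connected.

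We use the standard fact that a rational map $r$ between smooth connected groups with $r(xy)=r(x)r(y)$ extends to a homomorphism.

\begin{lemma}\label{lem:lift}
Let $G'\to G$ be a central quotient with thin kernel $Z$, and let $\rho:X\to G$ be a homomorphism with $X$ smooth and connected. Then $\rho$ has at most one lift to a homomorphism $X\to G'$. It has one whenever it lifts to a rational map.
\end{lemma}
\begin{proof}
Two lifts differ by a morphism $X\to Z$, which is constant and so trivial. If $r$ is a rational lift, then $r(xy)^{-1}r(x)r(y)$ is a constant $\zeta\in Z(k)$. The map $\zeta^{-1}r$ is multiplicative, and so extends to a homomorphism lifting $\rho$.
\end{proof}

\subsubsection{Central quotients}
A cocharacter $\lambda$ of a smooth connected group $G$ determines the unipotent subgroup $U_G(\lambda)\subseteq\DD(G)$ of \cite[\S2.1]{CGP15}. For a field extension $E/k$, let $G(E)^+$ be the subgroup generated by all the $U_G(\lambda)(E)$, with $\lambda$ defined over $k$. Homomorphisms respect these subgroups.

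Let $f:G'\to G$ be a central quotient. Every cocharacter of $G$ has a positive multiple that lifts to $G'$, and $f$ induces isomorphisms $U_{G'}(\lambda')\cong U_G(f\lambda')$; see \cite[Cor.~2.1.9, Prop.~2.2.12]{CGP15}. Hence
\begin{equation}\label{eq:plus} f(G'(E)^+)=G(E)^+ .\end{equation}

A smooth connected solvable normal subgroup of a pseudo-semisimple group has trivial image in the geometric semisimple quotient. It is therefore unipotent, hence trivial. In particular, pseudo-semisimple groups have thin centre.

\begin{lemma}\label{lem:central}
Let $f:G'\to G$ be a central quotient with $G'$ perfect.
\begin{enumerate}
\item We have $f^{-1}(Z_G)=Z_{G'}$.
\item If $G'$ is pseudo-semisimple, then $G$ is pseudo-semisimple if and only if $Z_{G'}/\ker f$ is thin.
\item If $G$ is pseudo-semisimple and $\ker f$ is thin, then $G'$ is pseudo-semisimple.
\end{enumerate}
\end{lemma}
\begin{proof}
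(i). For an $R$-point $z$ of $f^{-1}(Z_G)$, the map $g\mapsto[g,z]$ is a homomorphism $G'_R\to(\ker f)_R$. It is trivial since $G'$ is perfect.

(ii). By (i), $Z_G=Z_{G'}/\ker f$, so the condition is necessary. For the converse, let $J$ be the $k$-unipotent radical of $G$. The commutator map of $G'$ factors through $G\times G$. The image of $G\times J$ generates a smooth connected normal subgroup of $G'$ inside the solvable group $f^{-1}(J)$, so it is trivial. Thus $J\subseteq Z_G$, and $J=1$ by thinness.

(iii). The $k$-unipotent radical of $G'$ lies in $\ker f$.
\end{proof}

\subsubsection{Groups of minimal type}
Let $G$ be pseudo-reductive with maximal torus $T$. We use the following facts from \cite[\S\S1.2, 2.3, 3.1, 3.3]{CGP15}. The Cartan subgroup $C=Z_G(T)$ is commutative and pseudo-reductive. A choice of simple roots $\Delta$ gives subgroups $U^\pm$ and an open cell $U^-\times C\times U^+$. The group $U^+$ is the product, in any order, of the root groups $U_b$ of the positive non-divisible roots. If $G$ is perfect, then $U^+$ and $U^-$ generate it.

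Two further results reduce matters to CP-groups. First, $G/\CC_G$ is pseudo-reductive of minimal type, and has the same geometric reductive quotient as $G$ \cite[Prop.~9.4.2]{CGP15}. Second, each pseudo-semisimple group is a central quotient of a simply connected pseudo-semisimple group \cite[Thm.~5.1.3]{CP16}.

The next definition records the shape of the root groups in a CP-group. Notice that squaring is a morphism $\ul K\to\ul F$ when $F=kK^2$.

\begin{defn}\label{def:datum}
A \emph{datum} $D$ consists of integers $0\le m<N$ and elements $e_1,\dots,e_N$, purely inseparable over $k$, with $e_N=1$ and subject to the condition below. Put
\[K=k(e_1,\dots,e_N),\qquad F=kK^2,\qquad U_D=\ul K^{m}\times\ul F^{N-m}.\]
Write a point of $U_D$ as $u=(y_1,\dots,y_m,x_{m+1},\dots,x_N)$, set $x_i=y_i^2$ for $i\le m$, and define
\[\psi:U_D\to\ul K,\qquad \psi(u)=\sum_{i=1}^N x_ie_i .\]
We require $\psi$ to be injective on $k$-points. Let $U_D^\times=\psi^{-1}(\ul K^\times)$ and $u_0=(0,\dots,0,1)$.
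\end{defn}

When $m=0$, a datum is a space $V$ as in the introduction, together with a basis.

\begin{prop}[Conrad--Gabber--Prasad, Conrad--Prasad]\label{prop:CP}
Let $H$ be a CP-group, with $T$, $C$ and $\Delta$ as above. There are a split simply connected semisimple subgroup $M\supseteq T$, a finite purely inseparable extension $L/k$, and a homomorphism $i:H\to\R_{L/k}(M_L)$ extending the natural inclusion of $M$, with the following properties. Fix a pinning $\iota_a:\SL_2\to M$, $a\in\Delta$, where $\iota_a$ belongs to whichever of $a$ and $2a$ is a root of $M$.
\begin{enumerate}
\item The map $i$ embeds $C$ in $\R_{L/k}(T_L)$, and is injective on $H(E)$ for every separable field extension $E/k$.
\item For each $a\in\Delta$ there are a datum $D_a$, whose field lies in $L$, and an isomorphism $x_a:U_{D_a}\to U_a$ such that
$i(x_a(u))=\iota_a\left(\begin{smallmatrix}1&\psi(u)\\0&1\end{smallmatrix}\right)$.
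\end{enumerate}
\end{prop}

Here $M$ is a Levi subgroup \cite[Thm.~3.4.6]{CGP15} and $i$ is the map $i_H$ of \cite[\S9.4]{CGP15}. Part (ii) is the description of the root groups in \cite[\S3.1, Thm.~3.4.1]{CP16} for reduced root systems, where $m=0$, and in \cite[\S9.8]{CGP15} for non-reduced ones; see also \cite{BRSS24} and \cite[Table~1]{BS24}. In the notation used there for a multipliable root, $e_1,\dots,e_m$ is a $K^2$-basis of $V^{(2)}$ and $e_{m+1},\dots,e_N$ is an $F$-basis of $V'$. We may take $e_N=1$ because $M\subseteq H$.

\subsection{A group of symmetric matrices}\label{sec:W}

Fix a datum $D$. Consider pairs $(c,z)$, where $c$ is a symmetric $N\times N$ matrix over $\ul F$ and $z$ is a symmetric $m\times m$ matrix over $\ul K$. Let $W$ be the additive group of pairs satisfying
\begin{align}
c_{ij}&=z_{ij}^2 &&(i,j\le m),\label{eq:W1}\\
z_{ii}&=\textstyle\sum_j c_{ij}e_j &&(i\le m),\label{eq:W2}\\
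c_{ii}&=\textstyle\sum_j c_{ij}^2e_j^2 &&(i>m).\label{eq:W3}
\end{align}
Define linear maps with values in $\ul F$ and $\ul{\Omega^1_{K/k}}$ by
\[\varepsilon(c,z)=\sum_i c_{ii}e_i^2,\qquad \delta(c,z)=\sum_{i,j}c_{ij}\,e_i\,de_j .\]
For $u\in U_D^\times$, let $w(u)$ be the pair with
\[c_{ij}=x_ix_j/\psi(u)^2,\qquad z_{ij}=y_iy_j/\psi(u).\]
Substitution shows that $w$ is a morphism $U_D^\times\to W$. Since $d$ is $F$-linear, we also have
\begin{equation}\label{eq:dlog}\varepsilon(w(u))=1,\qquad \delta(w(u))=d\psi(u)/\psi(u).\end{equation}

For $1\le i<N$, let $P_i\subseteq U_D^\times$ be the subscheme where the first $i-1$ coordinates of $u$ are $0$ and the $i$th is $1$. It is a non-empty open subscheme of an affine space of positive dimension.

\begin{prop}\label{prop:chol}
The group $W$ is smooth, its identity component is $W^0=W\cap\ker\varepsilon$, and the map
\[P_1\times\dots\times P_{N-1}\to W^0,\qquad (u_i)\mapsto\sum_i\bigl(w(u_i)+w(u_0)\bigr)\]
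is an open immersion.
\end{prop}
\begin{proof}
Let $W_i\subseteq W$ be the subgroup where the first $i-1$ rows of $c$ and $z$ vanish. Let $W_i'\subseteq W_i$ be the open subscheme where $c_{ii}$ is invertible. We claim that, for $i<N$,
\[P_i\times W_{i+1}\to W_i',\qquad (u,\omega)\mapsto w(u)+\omega\]
is an isomorphism.

Given a point $(c,z)$ of $W_i'$, put $x_j=c_{ij}/c_{ii}$ for all $j$. For $j\le m$, put $y_j=z_{ij}/z_{ii}$ if $i\le m$, and $y_j=0$ if $i>m$. By \eqref{eq:W1} we have $x_j=y_j^2$, so this defines a point $u$ of $U_D$. If $i\le m$, then \eqref{eq:W1} and \eqref{eq:W2} give $\psi(u)=z_{ii}^{-1}$. If $i>m$, then \eqref{eq:W3} gives $\psi(u)^2=c_{ii}^{-1}$. In both cases $u\in P_i$, and $w(u)$ has the same $i$th row as $(c,z)$. Conversely, these formulae recover $u$ from $w(u)+\omega$. This proves the claim.

The group $W_N$ is defined by $c_{NN}=c_{NN}^2$, so it is the \'etale group $\{0,w(u_0)\}$. A group with a non-empty smooth open subscheme is smooth. By descending induction, each $W_i$ is smooth, and $\dim W_i>\dim W_{i+1}$.

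At a $k$-point of $W_i$ outside $W_i'$ we have $c_{ii}=0$. The equations then give $\sum_jc_{ij}e_j=0$, and the injectivity of $\psi$ makes the $i$th row vanish. So this point lies in $W_{i+1}$. It follows that $W_i'$ is dense in $W_i$.

Thus $P_1\times\dots\times P_{N-1}\times W_N$ is a dense open subscheme of $W$, and $W$ has two components. By \eqref{eq:dlog}, $\varepsilon$ is $0$ on one of them and $1$ on the other. The result follows.
\end{proof}

\begin{defn}\label{def:Gamma}
Put
\[\Gamma_D=\{(t,\omega)\in\ul K^\times\times W^0\mid dt/t=\delta(\omega)\}.\]
Let $\ZZ(D)=W\cap\ker\varepsilon\cap\ker\delta$ be the kernel of the projection $\Gamma_D\to\ul K^\times$, and let $C_D$ be its image. Set
\[\pi(D)=\ZZ(D)/\ZZ(D)^\natural,\qquad \hC_D=\Gamma_D/\ZZ(D)^\natural .\]
\end{defn}

So $\hC_D$ is an extension of $C_D$ by the thin unipotent group $\pi(D)$. For $m=0$ we recover the definitions in the introduction. By \eqref{eq:dlog}, $\psi$ lifts to a morphism
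\[\gamma:U_D^\times\to\Gamma_D,\qquad \gamma(u)=(\psi(u),\,w(u)+w(u_0)).\]
Put $P_0=\ul F^\times u_0\subseteq U_D^\times$.

\begin{cor}\label{cor:Gamma}
The group $\Gamma_D$ is a smooth connected extension of $W^0$ by $\ul F^\times$, and the map
\[P_0\times P_1\times\dots\times P_{N-1}\to\Gamma_D,\qquad (u_i)\mapsto\textstyle\prod_i\gamma(u_i)\]
is an open immersion. In particular, $C_D$ is the closure of the group generated by $\psi(U_D^\times(k))$.
\end{cor}
\begin{proof}
The kernel of $d$ on $K$ is $F$. So the kernel of $\Gamma_D\to W^0$ is $\ul F^\times$, and $\gamma$ maps $P_0$ isomorphically onto it. By Proposition~\ref{prop:chol}, the other factors give a section over a dense open subscheme of $W^0$.
\end{proof}

\begin{remark}
If $m=0$ and $V=K$, then $\psi:U_D^\times\to C_D$ is an isomorphism, so $\gamma$ gives a section of $\hC_D\to C_D$. Then $\hC_D\cong C_D\times\pi(D)$ as schemes. Hence $\pi(D)$ is smooth and connected as well as thin, so it is trivial.
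\end{remark}

\subsection{Construction of the extension}\label{sec:construct}

Fix a CP-group $H$ and keep the notation of Proposition~\ref{prop:CP}. Put
\[n_a=\iota_a\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right),\qquad a^\vee(t)=\iota_a\left(\begin{smallmatrix}t&0\\0&t^{-1}\end{smallmatrix}\right).\]
Let $E/k$ be a separable field extension. Then $L\otimes_kE$ is a field, and we may calculate in $H(E)$ by embedding it in $M(L\otimes_kE)$.

Take $0\ne u\in U_{D_a}(E)$ and put $t=\psi(u)$. The image of $\psi$ is stable under multiplication by squares, so $t^{-1}=t^{-2}t$ is also a value of $\psi$. The identity
\begin{equation}\label{eq:sl2}
\begin{pmatrix}1&0\\t^{-1}&1\end{pmatrix}\begin{pmatrix}1&t\\0&1\end{pmatrix}\begin{pmatrix}1&0\\t^{-1}&1\end{pmatrix}=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}\begin{pmatrix}0&1\\1&0\end{pmatrix}
\end{equation}
gives an element $h_a(u)\in H(E)^+$ with $i(h_a(u))=a^\vee(t)$ and
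\begin{equation}\label{eq:rank1}x_a(u)\in U_{-a}(E)\,h_a(u)n_a\,U_{-a}(E).\end{equation}
This element commutes with $T(k)$, so it lies in $C(E)$. Let $A_E\subseteq C(E)$ be the subgroup generated by all the $h_a(u)$, $a\in\Delta$.

\begin{lemma}\label{lem:bruhat}
We have $\langle U^+(E),U^-(E)\rangle\cap C(E)\subseteq A_E$. Moreover, the coroots identify $C$ with $\prod_{a\in\Delta}C_{D_a}$.
\end{lemma}
\begin{proof}
For $c\in C(E)$, write $c\,x_a(u_0)c^{-1}=x_a(u)$. Then $cn_ac^{-1}=h_a(u)n_a$, so the $n_a$ normalise $A_E$. The group generated by the $n_a$ lies in $M(\F_2)$, for the $\F_2$-structure given by the pinning, and $T(\F_2)=1$. Therefore $\mathcal N:=\langle A_E,\ n_a\ (a\in\Delta)\rangle$ meets $C(E)$ in $A_E$.

We claim that $\Sigma:=U^+(E)\,\mathcal N\,U^+(E)$ is stable under left multiplication by each $n_a$. As $n_a$ permutes the positive root groups other than $U_a$, it suffices to show that $n_ax_a(u)n\in\Sigma$ for $n\in\mathcal N$. This is clear if $u=0$ or $n^{-1}U_an\subseteq U^+$. Otherwise $n^{-1}U_{-a}n\subseteq U^+$, and \eqref{eq:rank1} gives
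\[n_ax_a(u)n\in U_a(E)\cdot n_ah_a(u)n_an\cdot U^+(E)\subseteq\Sigma .\]
Hence $\Sigma$ contains the group generated by $U^+(E)$ and the $n_a$, which contains $U^-(E)$. By uniqueness in the Bruhat decomposition of $M(L\otimes_kE)$, we have $\Sigma\cap C(E)=\mathcal N\cap C(E)=A_E$.

Finally, $\langle U^+(k),U^-(k)\rangle$ is dense in $H$. Intersecting with the open cell and projecting to $C$ shows that $A_k$ is dense in $C$. The simple coroots of $M$ are a basis for the cocharacters of $T$, so Corollary~\ref{cor:Gamma} gives the last assertion.
\end{proof}

Write $\Gamma$, $\hC$ and $\pi$ for the products over $a\in\Delta$ of the groups $\Gamma_{D_a}$, $\hC_{D_a}$ and $\pi(D_a)$. Thus $\hC$ is an extension of $C$ by the thin group $\pi$.

\begin{prop}\label{prop:exist}
There are a central quotient $f:\hH\to H$ and an isomorphism $j:\hC\to f^{-1}(C)$ over $C$. In particular, $\ker f\cong\pi$.
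\end{prop}
\begin{proof}
Let $\OO=U^-\times C\times U^+$ be the open cell of $H$. Then $\hO=U^-\times\hC\times U^+$ is a $\pi$-torsor over $\OO$. For generic $u\in U^+$ and $v\in U^-$, write
\[uv=\alpha(u,v)\,\kappa(u,v)\,\beta(u,v)\in U^-CU^+ .\]
Apply Lemma~\ref{lem:bruhat} with $E=k(U^+\times U^-)$. It shows that $\kappa$ is a product of elements $h_a(u')^{\pm1}$, each of which lifts to $\hC(E)$ by means of $\gamma$. So $\kappa$ has a rational lift $\hat\kappa$ to $\hC$.

Let $\hC$ act on $U^\pm$ through $C$, and define a rational map $\hO\times\hO\dashrightarrow\hO$ by
\[(v,c,u)*(v',c',u')=\bigl(v\cdot c\alpha c^{-1},\ c\hat\kappa c',\ c'^{-1}\beta c'\cdot u'\bigr),\]
where $\alpha$, $\hat\kappa$ and $\beta$ are evaluated at $(u,v')$. This covers the multiplication of $H$, and is $\pi$-equivariant in each variable. The maps $(x,y)\mapsto(x,x*y)$ and $(x,y)\mapsto(x*y,y)$ are birational, since they are equivariant maps of torsors covering birational maps.

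The two products $x*(y*z)$ and $(x*y)*z$ differ by a rational map to $\pi$, hence by a constant $\zeta$. One can pass from $((x*y)*z)*t$ to $x*(y*(z*t))$ in either two or three rebracketings. So $\zeta^2=\zeta^3$, and $*$ is associative.

By Weil's theorem \cite[\S5.1, Thm.~5]{BLR90}, there is a smooth connected $k$-group scheme $\hH$ sharing a dense open subscheme $X$ with $\hO$, whose multiplication extends $*$. The projection $X\to\OO$ extends to a surjective homomorphism $f:\hH\to H$.

The group $\hC$ acts freely on $\hO$ by $c_0\cdot(v,c,u)=(c_0vc_0^{-1},c_0c,u)$, and we have $(c_0\cdot x)*y=c_0\cdot(x*y)$. So the rational map $(c_0,x)\mapsto(c_0\cdot x)x^{-1}$ to $\hH$ is independent of $x$. It defines a homomorphism $j:\hC\to\hH$ over $H$ such that
\begin{equation}\label{eq:j} j(c_0)x=c_0\cdot x\qquad\text{whenever $x$ and $c_0\cdot x$ are points of $X$.}\end{equation}

Given an $R$-point $c_0$ of $\ker j$, we can find such an $x$ after a faithfully flat extension of $R$. Then $c_0\cdot x=x$, so $c_0=1$. Similarly, given an $R$-point $g$ of $\ker f$, we can find $x$ with $x$ and $gx$ both in $X$. These points have the same image in $\OO$, so $gx=\zeta\cdot x$ for some point $\zeta$ of $\pi$. By \eqref{eq:j}, $g=j(\zeta)$. Thus $j$ identifies $\pi$ with $\ker f$ and $\hC$ with $f^{-1}(C)$. In particular $\hH$ is affine.

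The centraliser of $\ker f$ is a normal subgroup of $\hH$ containing the commutative group $f^{-1}(C)$. The conjugates of $C$ are dense in $H$, so this centraliser is $\hH$.
\end{proof}

We identify $\hC$ with its image, which is a Cartan subgroup of $\hH$, and write $q:\Gamma\to\hC\subseteq\hH$ for the natural map.

\begin{lemma}\label{lem:generic}
Let $E=k(\Gamma)$ and let $\eta\in\Gamma(E)$ be the generic point. Then $q(\eta)\in\hH(E)^+$. Consequently $\hH$ is pseudo-semisimple and simply connected, and $\CC_{\hH}=\pi$.
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:Gamma}, $fq(\eta)$ is a product of elements $h_a(u)$, so it lies in $H(E)^+$. By \eqref{eq:plus}, we have $q(\eta)=g\zeta$ with $g\in\hH(E)^+$ and $\zeta\in\pi(E)=\pi(k)$.

Now $g$ is a finite product of rational maps from $\Gamma$ to groups $U_{\hH}(\lambda)$. Evaluate these at a point $\eta_0\in\Gamma(k)$ where all are defined. We get $q(\eta_0)=g_0\zeta$ with $g_0\in\hH(k)^+$, and so $q(\eta\eta_0^{-1})\in\hH(E)^+$. Translation by $\eta_0$ induces a $k$-automorphism of $E$ taking $\eta\eta_0^{-1}$ to $\eta$. This proves the first statement.

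It follows that $\DD(\hH)$ contains $\hC$, and hence $\ker f$. It also maps onto $H$, so $\hH$ is perfect. By Lemma~\ref{lem:central}(iii), $\hH$ is pseudo-semisimple. The other statements hold because $\pi$ is unipotent and $H$ is a CP-group.
\end{proof}

\subsection{The classification}

\begin{prop}\label{prop:univ}
Let $G'\to G$ be a central quotient with thin kernel. Then every homomorphism $\rho:\hH\to G$ lifts uniquely to a homomorphism $\hH\to G'$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:generic}, $\rho q(\eta)$ lies in $G(E)^+$, so it lifts to $G'(E)$ by \eqref{eq:plus}. Lemma~\ref{lem:lift} now lifts $\rho q$ to a homomorphism $\Gamma\to G'$. This sends the smooth connected group $\ker q$ into a thin group, and so kills it. Therefore $\rho|_{\hC}$ lifts to $G'$.

The open cell of $\hH$ is $U_{\hH}(-\lambda)\times\hC\times U_{\hH}(\lambda)$ for a suitable $\lambda$. The outer factors map into the groups $U_G(\mp\rho\lambda)$, which lift to $G'$. Hence $\rho$ lifts on the open cell, and we apply Lemma~\ref{lem:lift} again.
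\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Part (i) is Proposition~\ref{prop:exist} and Lemma~\ref{lem:generic}. By Proposition~\ref{prop:univ}, the extension is independent of all choices, up to unique isomorphism.

(ii). The quotients listed are pseudo-semisimple by Lemma~\ref{lem:central}(ii). Conversely, let $G$ be pseudo-semisimple. Choose a central quotient $\widetilde G\to G$ with $\widetilde G$ simply connected and pseudo-semisimple. Then $H:=\widetilde G/\CC_{\widetilde G}$ is a CP-group. The kernel $\CC_{\widetilde G}$ is central, hence thin, so $\hH\to H$ lifts to a homomorphism $\hH\to\widetilde G$. This is surjective because $\widetilde G$ is perfect, and its kernel lies in $\pi$. By Lemma~\ref{lem:central}(i), the composite $\hH\to G$ has central kernel $Z$. By Lemma~\ref{lem:central}(ii), $Z_{\hH}/Z$ is thin.

(iii). Suppose that $G$ is a central quotient of both $\hH_1$ and $\hH_2$. Both kernels are thin, so Proposition~\ref{prop:univ} gives a unique isomorphism $\hH_1\cong\hH_2$ over $G$. Since $H_i=\hH_i/\CC_{\hH_i}$, it induces an isomorphism $H_1\cong H_2$. In the same way $\Aut(\hH)=\Aut(H)$, and the first assertion follows.

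Let $\theta\in\Aut(\hH)$, and let $\widehat T$ be the maximal torus of $\hC$. Inner automorphisms are trivial on the centre, so we may assume that $\theta$ preserves $\widehat T$ and $\Delta$. In the types listed there are no diagram automorphisms, so $\theta$ is trivial on $\widehat T$. Then $c\mapsto\theta(c)c^{-1}$ is a homomorphism from the smooth connected unipotent group $\hC/\widehat T$ to the commutative pseudo-reductive group $\hC$. It is therefore trivial. So $\theta$ is the identity on $\hC\supseteq Z_{\hH}$.
\end{proof}

If $G$ is simply connected, we can take $\widetilde G=G$ in this proof. Together with Lemma~\ref{lem:central}(iii), that gives the following.

\begin{cor}\label{cor:sc}
The simply connected pseudo-semisimple groups are the groups $G=\hH/Z$ with $Z\subseteq\pi$ and $\pi/Z$ thin. For such a group, $\CC_G=\pi/Z$.
\end{cor}

\subsection{Arbitrary ground fields}\label{sec:anyfield}

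Let $k$ be any field of characteristic $2$, with separable closure $k_s$. If $G$ is a pseudo-semisimple $k$-group, then $G_{k_s}$ is a central quotient of a group of the kind just constructed. By Proposition~\ref{prop:univ}, semilinear automorphisms of $G_{k_s}$ lift uniquely to that group, so it descends to $k$. In particular $\hH$ is defined for each CP-group $H$ over $k$. Every pseudo-semisimple $k$-group is then a central quotient of $\hH$ for a unique such $H$.

\begin{cor}\label{cor:anyfield}
A $k$-group $G$ is pseudo-reductive if and only if
\[G\cong(\hH\rtimes\Cs)/\hC,\]
where $H$ is a CP-group, $\hC$ is a Cartan subgroup of $\hH$, and $\Cs$ is a commutative pseudo-reductive group acting on $\hH$ and centralising $\hC$. Here $\hC$ is embedded antidiagonally, by means of a homomorphism $\hC\to\Cs$ compatible with the actions on $\hH$. The group $H$ is determined by $G$.
\end{cor}
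\begin{proof}
Such a quotient is pseudo-reductive by \cite[Prop.~1.4.3]{CGP15}. Its derived group is a central quotient of $\hH$, which determines $H$.

Conversely, let $\Cs$ be a Cartan subgroup of a pseudo-reductive group $G$. Then $G=\DD(G)\Cs$, the group $\DD(G)$ is pseudo-semisimple, and $\Cs\cap\DD(G)$ is a Cartan subgroup of it \cite[\S1.2]{CGP15}. Take the central quotient $\rho:\hH\to\DD(G)$, and let $\hC=\rho^{-1}(\Cs)$, a Cartan subgroup of $\hH$.

Over $k_s$, conjugation by each $c\in\Cs(k_s)$ lifts uniquely to $\hH$. The lift is trivial on $\hC$, by Lemma~\ref{lem:lift}. On the other two factors of the open cell $\hO$, which $\rho$ maps isomorphically into $G$, it is conjugation by $c$. So the lifts are given on $\hO$ by a morphism $\Cs\times\hO\to\hO$. Multiplication $\hO\times\hO\to\hH$ is smooth and surjective, and $\Cs(k_s)$ is dense in $\Cs$. Hence this morphism extends to an action of $\Cs$ on $\hH$, which descends to $k$ by uniqueness. The surjection $\hH\rtimes\Cs\to G$, $(x,c)\mapsto\rho(x)c$, has the required kernel.
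\end{proof}

\section{Computing the kernel}\label{partii}

We again take $k$ separably closed of characteristic $2$. Recall from \cite[IV, \S3, no.~6]{DG70} that the subgroups of vector groups are the commutative groups with zero Verschiebung. They are defined by additive polynomials, they are closed under quotients, and $\mathrm{Hom}(-,\Ga)$ is exact on them.

\subsection{Two chains of subspaces}

The equations $\varepsilon=\delta=0$ define a $k$-vector space $Y$ of pairs $(c,z)$. Equations \eqref{eq:W1}--\eqref{eq:W3} then present $\ZZ(D)$ as the kernel of a homomorphism
\[\varphi=\ell+s:\ul Y\to\ul{Y'},\]
where $\ell:Y\to Y'$ is linear, and $s:Y\to Y'$ is additive with $s(\lambda y)=\lambda^2s(y)$. For any such pair $(\ell,s)$, define subspaces
\begin{align*}
Y_0&=Y,& Y_{i+1}&=s^{-1}(\ell(Y_i)),& Y_\infty&=\textstyle\bigcap_i Y_i,\\
J_0&=0,& J_{i+1}&=Y_\infty\cap\ell^{-1}\langle s(J_i)\rangle,& J&=\textstyle\bigcup_i J_i,
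\end{align*}
where $\langle\ \rangle$ denotes $k$-span. The first chain decreases and the second increases, so each is stationary after at most $\dim Y$ steps.

\begin{prop}\label{prop:linear}
Let $Z=\ker\varphi$. Then $Z^\natural=Z\cap\ul J$, this group has dimension $\dim(Y_\infty\cap\ker\ell)$, and
\[Z/Z^\natural\cong\ker\bigl(\ell+s:\ \ul{Y/J}\to\ul{Y'/\ell(J)}\bigr).\]
\end{prop}
\begin{proof}
If $y\in Z(k)$ then $s(y)=\ell(y)$, so $y\in Y_\infty$ by induction. Also $s(Y_\infty)\subseteq\ell(Y_\infty)$. Hence $\varphi$ restricts to a map $\ul{Y_\infty}\to\ul{\ell(Y_\infty)}$ with surjective differential. Its kernel is smooth and contains $Z(k)$, so is the largest smooth subgroup of $Z$. Its Lie algebra is $Y_\infty\cap\ker\ell=J_1$.

Next, $\ell(J)=\langle s(J)\rangle$. So $\varphi:\ul J\to\ul{\ell(J)}$ is also smooth and surjective, and its kernel $Z_J$ has Lie algebra $J_1$ too. It remains to show that $Z_J$ is connected. The formula for the quotient then follows from the snake lemma.

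Extend scalars to $\bark$, and let $\chi:Z_J\to\Z/2\subseteq\Ga$ be a homomorphism. Extend $\chi$ to an additive polynomial $P$ on $\ul J$. Then $P+P^2$ vanishes on $Z_J$, so equals $\theta\circ\varphi$ for an additive polynomial $\theta$. Since $\bark$ is perfect, we can write $\theta=\mu+\theta_1+\theta_1^2$ with $\mu$ linear and $\theta_1$ additive. Replacing $P$ by $P+\theta_1\circ\varphi$, we get $P+P^2=\mu\ell+\mu s$. Comparison of degrees shows that $P=\mu\ell$ and $P^2=\mu s$.

If $P$ vanishes on $J_i$, then $\mu$ vanishes on $\langle s(J_i)\rangle$, and so $P$ vanishes on $J_{i+1}$. Thus $\chi=0$. The component group of $Z_J$ is killed by $2$, so it is trivial.
\end{proof}

In particular, $\pi(D)$ is a subgroup of a vector group with explicit equations. For $m=0$, the group $C_D$ is the group $V^*_{K/k}$ of \cite{CP16,BS24}: the closure of the subgroup of $K^\times$ generated by the non-zero elements of $V$.

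\begin{cor}
Let $m=0$, and let $\overline Y_\infty$ be the limit of the first chain after $(\ell,s)$ has been extended to $\bark$. Then
\[\dim V^*_{K/k}=[F:k]\left(1+\binom N2\right)-\dim_\bark(\overline Y_\infty\cap\ker\ell).\]
\end{cor}
\begin{proof}
The first term is $\dim\Gamma_D$, by Corollary~\ref{cor:Gamma}. The second is $\dim\ZZ(D)$, by Proposition~\ref{prop:linear} over $\bark$.
\end{proof}

\subsection{Monomials and binary codes}\label{sec:mono}

Let $m=0$. It is useful to dispense with the basis. The matrix $c$ is a symmetric tensor in $V\otimes_FV$, and $\varepsilon$ and $\delta$ are induced by $v\otimes v'\mapsto vv'$ and $v\otimes v'\mapsto v\,dv'$. The map $\varphi$ takes values in the Frobenius twist $V^{[1]}$ of $V$ over $F$, and is determined by
\[\varphi(\lambda\, v\otimes v)=(\lambda+\lambda^2v^2)\,v^{[1]} .\]
So $\varphi$ and the space $Y=Y(V)$ are compatible with inclusions of subspaces of $K$.

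Now let $K=k(\xi_1,\dots,\xi_n)$, with $\xi_i^2\in k$ and $[K:k]=2^n$. Then $F=k$. The Laurent monomials in the $\xi_i$, taken up to scalars, form a group $\Lambda\cong\F_2^n$. Write $[g]$ for the class of $g$, and choose one monomial from each class to get a basis of $K$. For a symmetric tensor $c=\sum c_{gg'}\,g\otimes g'$, put
\[\tau(c)=\sum_g c_{gg}g^2\otimes(1,[g])\in k\otimes(\F_2\oplus\Lambda),\qquad \sigma(c)=\sum_{\{g,g'\}}c_{gg'}\,gg'\in K,\]
the second sum being over unordered pairs of distinct basis monomials.

We have $\Omega^1_{K/k}=K\otimes_{\F_2}\Lambda$, with $dg=g\otimes[g]$, and
\[\delta(c)=\sum_g c_{gg}g^2\otimes[g]+d\sigma(c).\]
Since $\sigma(c)$ has no constant term, it follows that
\begin{equation}\label{eq:tausigma}\varepsilon(c)=\delta(c)=0\iff\tau(c)=\sigma(c)=0 .\end{equation}

Let $A\subseteq\Lambda$ be a spanning subset containing $0$, and let $V_A$ be the span of the corresponding monomials. Define the binary code
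\[\BB(A)=\Bigl\{t\in\F_2^A\ \Big|\ \sum_{\alpha\in A} t_\alpha(1,\alpha)=0\Bigr\},\]
and let $\BB_4(A)$ be the subcode spanned by its words of weight four. Identify $V_A^{[1]}$ with $k^A$ by multiplying the coordinate at $g$ by $g^2$.

\begin{prop}\label{prop:code}
The map $\varphi$ sends $\ul{Y(V_A)}$ smoothly onto $\ul{k\otimes\BB(A)}$, and $\pi(V_A)$ is the constant group $\BB(A)/\BB_4(A)$.
\end{prop}
\begin{proof}
In these coordinates, $\ell(c)_g=c_{gg}g^2$ and $s(c)_g=\sum_{g'}(c_{gg'}gg')^2$. By \eqref{eq:tausigma}, $Y$ is the direct sum of its diagonal part and its part with zero diagonal. The map $\ell$ identifies the diagonal part with $k\otimes\BB(A)$, and there $s$ squares each coordinate.

The other part is $\ker\ell$. It is spanned by tensors supported on two pairs $\{g_1,g_2\}$ and $\{g_3,g_4\}$ with $[g_1g_2]=[g_3g_4]$. The map $s$ sends such a tensor to a non-zero multiple of the corresponding word of weight four, and each word of weight four occurs.

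So $s(Y)\subseteq\ell(Y)=k\otimes\BB(A)$, which proves the first assertion. Moreover $Y_\infty=Y$ and $J=J_2=\ell^{-1}(k\otimes\BB_4(A))$. By Proposition~\ref{prop:linear}, $\pi(V_A)$ is the kernel of $t\mapsto t+t^2$ on the vector group of $k\otimes(\BB(A)/\BB_4(A))$.
\end{proof}

\begin{example}
(i). If $V$ is spanned by $1,\xi_1,\dots,\xi_4$ and $\xi_1\xi_2\xi_3\xi_4$, then the only non-zero word has weight six. So $\pi(V)=\Z/2$.

(ii). Let $V$ be spanned by $1,\xi_1,\dots,\xi_4$ and $f=\xi_1\xi_2+\xi_3\xi_4$. The terms of degree $4$ and $3$ in $\sigma(c)=0$ force the coefficients of $f\otimes f$ and $f\otimes\xi_i$ to vanish. By \eqref{eq:tausigma}, $Y$ is the line spanned by the symmetrisation of $1\otimes f+\xi_1\otimes\xi_2+\xi_3\otimes\xi_4$. On this line $\ell=0$ and $s\ne0$, so $\pi(V)=\alpha_2$.

In each of (i) and (ii), there is therefore exactly one simply connected group of type $A_1$ with root space $V$ that is not of minimal type.

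(iii). For an example of type $BC_1$, take $m=2$ and $(e_1,e_2,e_3)=(\xi_1,\xi_2,1)$. Then $\varepsilon=\delta=0$ forces $c=0$. The remaining equations are $z_{11}=z_{22}=z_{12}^2=0$. So $\pi(D)=\R_{K/k}(\alpha_2)$, which has dimension $3$.
\end{example}

\subsection{Matrices in rank one}

The CP-groups of type $A_1$ are the groups $H_V=H_{V,K/k}\subseteq\R_{K/k}(\SL_2)$ generated by the upper and lower elementary matrices $x_\pm(v)$, $v\in\ul V$. The group $H_V$ determines $K$, and determines $V$ up to a factor in $K^\times$; see \cite[\S3.1]{CP16}. Let $D$ be the corresponding datum, and let $Q$ and $\VV$ be as in the introduction. Write $h(t)=\mathrm{diag}(t,t^{-1})$.

\begin{prop}\label{prop:vahlen}
The map $Q\to K$ induces a central quotient $\VV\to H_V$ with kernel $\ZZ(V)$, and $\hH_V\cong\VV/\ZZ(V)^\natural$.
\end{prop}
\begin{proof}
Squaring maps $\ul Q$ into $\ul F$, and $d:Q\to\Omega^1_{Q/F}$ has kernel $F$. Define $\delta_Q$ and $\Gamma_Q$ as in \S\ref{sec:W}, with $Q$ in place of $K$ and $X_i$ in place of $e_i$, where $X_N=1$. The proof of Corollary~\ref{cor:Gamma} applies to $\Gamma_Q$. So $\Gamma_Q\to\Gamma_D$ is a map of extensions of $W^0$ by $\ul F^\times$, and hence an isomorphism.

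The forms $X_i\,dX_i$ $(i<N)$ and $d(X_iX_j)$ $(i<j\le N)$ are linearly independent over $F$. So $\delta_Q$ is injective on $\ker\varepsilon$. Projection therefore identifies $\Gamma_D$ with the subgroup of $\ul Q^\times$ generated by the units in $\ul V$.

Let $X=x_-(\ul V)\,h(\Gamma_D)\,x_+(\ul V)$, a closed subscheme of the open cell of $\R_{Q/k}(\SL_2)$. By \eqref{eq:sl2}, it lies in $\VV$. For generic $u,v\in\ul V$, the element $t=1+uv=u(u^{-1}+v)$ lies in $\Gamma_D$, and
\[x_+(u)x_-(v)=x_-\bigl(t^{-2}(v+v^2u)\bigr)\;h(t)\;x_+\bigl(t^{-2}(u+u^2v)\bigr).\]
Also $h(\Gamma_D)$ normalises $x_\pm(\ul V)$. So generic products of points of $X$ lie in $X$, and the closure of $X$ is $\VV$.

Since $Q\to K$ has nilpotent kernel, the preimage in $\VV$ of the open cell of $H_V$ is $X$. Hence the kernel of $\VV\to H_V$ is $h(\ZZ(V))$. A point $t$ of $\ZZ(V)$ has $t^2\in\ul F$, and $t^2$ maps to $1$ in $\ul K$. So $t^2=1$ and $h(t)$ is scalar.

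Thus $\VV/\ZZ(V)^\natural$ is a central extension of $H_V$ by $\pi(V)$, in which the preimage of $C$ is $\hC$. Proposition~\ref{prop:univ} gives a map to it from $\hH_V$. By Lemma~\ref{lem:lift}, this map is the identity on $\hC$, so it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}(i)]
The group $\VV$ is perfect, since $x_\pm(\ul V)\subseteq U_\VV(\pm h|_{\Gm})$. The centre of $H_V$ consists of the $h(t)$ with $t^2=1$, and its preimage in $\VV$ is $S$. By Lemma~\ref{lem:central}(i), $Z_{\hH_V}=S/\ZZ(V)^\natural$. Any subgroup of $S$ with thin quotient contains $\ZZ(V)^\natural$. Now apply Theorem~\ref{thm:one}.
\end{proof}

\subsection{Which kernels occur}

By Corollary~\ref{cor:sc} and Proposition~\ref{prop:linear}, $\CC_G$ is a thin subgroup of a vector group whenever $G$ is simply connected and pseudo-semisimple. For the converse we encode arbitrary equations in the multiplication table of a space $V$.

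\begin{prop}\label{prop:realise}
If $[k:k^2]=\infty$, then each subgroup $Z$ of a vector group is a quotient of $\ZZ(V)$ for some $V$.
\end{prop}
\begin{proof}
Introduce new variables for the iterated squares occurring in the equations of $Z$. This presents $Z$ as the group of $(p_j,q_j)_{1\le j\le r}$ satisfying $p_j=q_j^2$ for all $j$, together with linear equations
\begin{equation}\label{eq:lin}\sum_j(a_{tj}p_j+b_{tj}q_j)=0\qquad(0\le t\le n).\end{equation}
By adding trivial equations, we may assume that $n\ge2$ and that $a_{0j}=b_{0j}=0$ for all $j$. Let $P\subseteq k^{2r}$ be the solution space of \eqref{eq:lin}.

\emph{The space $V$.} Choose square roots $\mu_t$ and $\nu_{tj}$ of distinct members of a $2$-basis of $k$. Put
\[\MM=\{1,\ \mu_t,\ \nu_{tj},\ \mu_t/\nu_{tj}\},\qquad f_j=\sum_t\bigl(\nu_{tj}+a_{tj}\mu_t/\nu_{tj}+b_{tj}\mu_t\bigr).\]
Call the classes $[\mu_t]$ and $[\nu_{0i}\nu_{0j}]$, $i\ne j$, \emph{reserved}. Let $\omega$ run over representatives of the non-zero, non-reserved classes of products of two elements of $\MM$. For each $\omega$, choose a square root $\zeta_\omega$ of a further member of the $2$-basis. Let $K$ be generated by all these square roots, and put
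\[V_0=\langle 1,\ \zeta_\omega,\ \zeta_\omega\omega\rangle,\qquad V=V_0\oplus\langle f_1,\dots,f_r\rangle .\]
The classes of $\nu_{tj}$ and $\mu_t/\nu_{tj}$ are among those of the $\omega$. So $V_0=V_A$ for a spanning subset $A$ of $\Lambda$, in the notation of \S\ref{sec:mono}.

\emph{A map $Y(V)\to P$.} Let $c\in Y(V)$, and write $c(e,e')$ for its coefficients in the displayed basis of $V$. By \eqref{eq:tausigma}, $\sigma(c)=0$. The part of $\sigma(c)$ involving $\zeta_\omega$ and no other $\zeta$ is $\zeta_\omega(v+\omega v')$, where
\[v=\sum_e c(e,\zeta_\omega)\,e,\qquad v'=\sum_e c(e,\zeta_\omega\omega)\,e,\]
and $e$ runs over $1,f_1,\dots,f_r$. Hence $v=\omega v'$.

Suppose that $f_j$ occurs in $v$ or $v'$. Then, for every $t$, the class $[\omega\nu_{tj}]$ is that of an element of $\MM$. The class $[\omega]$ involves at most two of the $\nu$'s, so we can choose $t$ such that it does not involve $\nu_{tj}$. Then $[\omega\nu_{tj}]$ is $[\nu_{tj}]$ or $[\mu_t/\nu_{tj}]$. So $[\omega]$ is zero or reserved, a contradiction. Thus
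\[c(f_j,\zeta_\omega)=c(f_j,\zeta_\omega\omega)=0 .\]

Next we read off the coefficients of the reserved monomials in $\sigma(c)$. The class $[\nu_{0i}\nu_{0j}]$ arises only from the pairs $\{\nu_{0i},\nu_{0j}\}$ and $\{\mu_0/\nu_{0i},\mu_0/\nu_{0j}\}$. The second pair contributes nothing, as $a_{0j}=0$. So $c(f_i,f_j)=0$ for $i\ne j$. The class $[\mu_t]$ arises only from the pairs $\{\nu_{tj},\mu_t/\nu_{tj}\}$ and $\{1,\mu_t\}$. Its coefficient is the left side of \eqref{eq:lin}, evaluated at
\[p_j=c(f_j,f_j),\qquad q_j=c(f_j,1).\]
These formulae therefore define a linear map $Y(V)\to P$ with kernel $Y(V_0)$. Moreover, the $f_j$-coordinate of $\varphi(c)$ is $p_j+q_j^2$. So we obtain a homomorphism $\ZZ(V)\to Z$.

\emph{Surjectivity.} Given a vector in $P$, start with the tensor
\[c=\sum_j\bigl(p_j\,f_j\otimes f_j+q_j(f_j\otimes1+1\otimes f_j)\bigr).\]
The reserved coefficients of $\sigma(c)$ vanish, so $\sigma(c)$ is a linear combination of the $\omega$. Cancel it by adding multiples of $\zeta_\omega\otimes\zeta_\omega\omega+\zeta_\omega\omega\otimes\zeta_\omega$. Then cancel $\tau(c)$ by adding a diagonal tensor on $V_0$. This is possible because the vectors $(1,\alpha)$, $\alpha\in A$, span $\F_2\oplus\Lambda$. Hence $Y(V)\to P$ is surjective.

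Now take an $R$-point of $Z$, and lift it to $c\in Y(V)\otimes R$. The $f_j$-coordinates of $\varphi(c)$ vanish, so $\varphi(c)\in V_0^{[1]}\otimes R$. By Proposition~\ref{prop:code} applied to $K=V_\Lambda$, we also have $\varphi(c)\in\BB(\Lambda)\otimes R$. Therefore $\varphi(c)\in\BB(A)\otimes R$. By Proposition~\ref{prop:code} applied to $V_0$, after a faithfully flat extension of $R$ there is $c_0\in Y(V_0)\otimes R$ with $\varphi(c_0)=\varphi(c)$. Then $c+c_0$ is a point of $\ZZ(V)$ lifting the given point of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}(ii)]
Necessity was noted at the start of this section. Let $Z$ be a thin subgroup of a vector group. The quotient map $\ZZ(V)\to Z$ of Proposition~\ref{prop:realise} kills $\ZZ(V)^\natural$, so $Z\cong\pi(V)/Z_1$ for some subgroup $Z_1$. By Corollary~\ref{cor:sc}, $G=\hH_V/Z_1$ is a simply connected pseudo-simple group of type $A_1$ with $\CC_G\cong Z$.
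\end{proof}

\end{document}
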